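\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\numberwithin{equation}{section}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\di}{div}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\HH}{\mathbb H}
\newcommand{\Hi}{\mathsf H}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fn}{\mathfrak n}
\newcommand{\nr}{^{\mathrm{near}}}
\newcommand{\fr}{^{\mathrm{far}}}
\newcommand{\gef}{\gamma_{\mathrm{eff}}}

\title[Singularities for the free boundary IPM equation]{Splash and Cusp Singularities for the Free Boundary Incompressible Porous Media Equation}
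\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The free surface of a homogeneous Darcy fluid under gravity never steepens if it starts as a graph. We prove that arbitrarily small variations of the density can drive it to a singularity in finite time. For every $L>1$ we construct smooth graphs of slope less than $L$, and smooth densities arbitrarily close to $1$ in $C^k$, for which the surface overturns and touches itself. This happens for an open set of data in Sobolev spaces. We also construct data of the same kind for which the surface stays a graph and forms a cusp. The Rayleigh--Taylor condition holds up to the singular time in both cases, and there is no forcing. An a priori inequality for the slope shows that $L=1$ is the exact threshold for the mechanism.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

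In the incompressible porous media (IPM) equation
\begin{equation}\label{IPM}
\p_t\rho+u\cdot\nabla\rho=0,\qquad u+\nabla p=-\rho e_y,\qquad \di u=0,
\end{equation}
a density $\rho$ is moved by the Darcy flow that its own weight produces. On fixed domains the local theory goes back to \cite{CGO}. Blow-up of $\nabla\rho$ from smooth data was obtained with a source term in \cite{CMZ,ABC}, and recently without one in \cite{Zheng,Dai}. The data in these works are built from infinitely many tuned oscillations.

When the fluid lies under a dry region and $\rho$ is constant, \eqref{IPM} is the one-phase Muskat problem. Its free surface can touch itself if it does not start as a graph \cite{CCFG}. Graphs behave very differently. Their slope obeys a maximum principle \cite{AMS}, and Lipschitz graphs of any size give unique global solutions \cite{DGN,AK}. For two homogeneous fluids, graphs can overturn \cite{CCFGL} and then break down \cite{CCFG13}, but they leave the stable regime on the way. Zlato\v s \cite{Zl} found singularities in the stable regime when the interface touches a rigid bottom.

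Latocca and Nguyen \cite{LN} introduced the problem with both a free surface and a variable density. They proved local well-posedness for graphs, under a stability condition and for small perturbations of a stratified density. Wan and Yang \cite{WY} added surface tension and obtained global solutions near stable equilibria. As far as we know, it was open whether the global theory of graphs survives a variable density, and no singularity had been obtained from a graph. We show here that the surface can become singular in two different ways, without leaving the stable regime.

\subsection{Setting of the problem}
We work in two dimensions and in infinite depth. Equation \eqref{IPM} holds in a domain $\Omega(t)$ with $\Omega(0)=\{y<f_0(x)\}$, and
\begin{equation}\label{BC}
p=0\ \text{ on }\p\Omega(t),\qquad \p\Omega(t)\text{ moves with normal velocity }u\cdot n,\qquad u\to0\ \text{ at infinity}.
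\end{equation}
We write $\rho=\gamma+g$, where $\gamma>0$ is a constant and $g$ decays. The \emph{Rayleigh--Taylor condition} is $-\p_np>0$ on $\p\Omega(t)$, with $n$ the outer normal. When the surface is the graph of $f$, this is the positivity of
\[
\mathcal T=-(-\p_xf,1)\cdot\nabla p|_{y=f},
\]
which for $g=0$ is the stability functional of \cite{LN}.

We parametrize the surface by the boundary values of a conformal map from a half-plane, asymptotic to an isometry at infinity. The parameter is $\xi\in\R$. We let $\theta(\xi,t)$ be the tangent angle, and we define $A(\xi,t)$ by $A\,d\xi=-\p_np\,d(\text{arc length})$.

A solution \emph{splashes} at time $T$ if its surface is embedded for $t<T$ and not for $t=T$, while on all of $[0,T]$ the surface is a regular $C^2$ curve and $\rho,u$ are $C^1$ up to the boundary in the conformal variable.

\subsection{Main results}
Given $L>1$, $k\in\mathbb N$ and $\mu>0$, we consider data such that
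\begin{equation}\label{data}
\gamma=1,\quad f_0\in C_c^\infty(\R),\quad g_0\in C_c^\infty(\Omega(0)),\quad
\|f_0'\|_{L^\infty}<L,\quad \|f_0''\|_{C^k}+\|g_0\|_{C^k}<\mu .
\end{equation}

\begin{theo}[Stable splash]\label{thm:splash}
For all $L>1$, $k\in\mathbb N$ and $\mu>0$ there are data \eqref{data} whose solution splashes at a finite time $T$ and satisfies the Rayleigh--Taylor condition on $[0,T]$. The same conclusion holds for all data in a neighborhood of $(f_0,g_0)$ in $H^6(\R)\times H^6(\R^2)$.
\end{theo}

In the last statement the density is restricted to the fluid domain. No symmetry or support condition is imposed.

\begin{theo}[Cusp]\label{thm:cusp}
For all $L>1$, $k\in\mathbb N$ and $\mu>0$ there are data \eqref{data} and a time $T<\infty$ with the following properties.
\begin{enumerate}
\item[(i)] On $[0,T)$ the solution is smooth and its surface is a graph $y=f(x,t)$. The velocity and all spatial derivatives of $\rho$ are bounded, and $\inf_{\R\times[0,T)}\mathcal T>0$.
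\item[(ii)] As $t\to T$ we have $\p_x^2f(0,t)\asymp(T-t)^{-2}$. The limiting surface satisfies $f(x,T)-f(0,T)\sim c|x|^{2/3}$ as $x\to0$, with $c>0$.
\end{enumerate}
\end{theo}

\begin{theo}[Slopes below $1$]\label{thm:slope}
Consider a smooth solution that satisfies the Rayleigh--Taylor condition and has $g$ compactly supported in the fluid. Let $\Theta(t)=\|\theta(t)\|_{L^\infty}$. There is an absolute constant $C$ such that, for almost every $t$ with $\Theta(t)\le\pi/4$,
\begin{equation}\label{slope}
\frac{d}{dt}\Theta^4\le C\,\|\p_\xi^2A\|_{L^\infty}\|\theta\|_{L^2}^2 .
\end{equation}
In contrast, for each $L>1$ the solutions with data \eqref{data} in Theorems \ref{thm:splash} and \ref{thm:cusp} can be chosen so that $\int_0^T\|\p_\xi^2A\|_{L^\infty}\|\theta\|_{L^2}^2\,dt$ is arbitrarily small.
\end{theo}

We add three comments.

(i) \underline{The threshold}. The function $A$ is constant when $g=0$. The integral in Theorem \ref{thm:slope} is invariant under the scalings of the problem, and it measures the total action of the density on the surface. A slope below $1$ can reach $1$ only after a definite amount of action. A slope above $1$ can become infinite after an arbitrarily small amount.

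(ii) \underline{The type of the cusp}. Cusps of this order are familiar in the ill-posed Hele-Shaw problem with suction. They are not formed by flows with positive pressure \cite{Ho,Sa}. Here the pressure is positive along the surface, but a region of negative pressure reaches the tip exactly at time $T$.

(iii) \underline{What is not proved}. The support of $g_0$ is large, and we do not claim that $g_0$ is small in $L^2$. We do not claim that the cusp is stable. We also leave open whether a strong density contrast can make a flat surface singular.

\subsection{Heuristics}
Take a V-shaped valley with sides of slope $\tan(\pi\nu/2)$, rounded at a small scale $R$. Suppose that $\rho$ is constant near it, and work in a frame that falls with the fluid. The pressure is harmonic in a sector of opening $(1+\nu)\pi$. Its first two even modes are homogeneous of degrees $1/(1+\nu)$ and $3/(1+\nu)$. The first one fills the valley from the bottom and smooths it. A heavy blob under the valley can cancel this mode and leave the second one, which pushes the two sides together while the tip stays in place. The flux into a neighborhood of size $R$ of the tip is then of order $R^{3/(1+\nu)}$, and the available area is of order $R^2$. So the solution cannot live longer than
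\[
R^{\,2-\frac3{1+\nu}} .
\]
This tends to $0$ with $R$ exactly when $\nu>1/2$, that is, when the slope exceeds $1$.

\subsection{Method of proof}
We use the conformal formulation of Polubarinova-Kochina and Galin. We also use the classical fact that a Hele-Shaw flow preserves the singularities of the Schwarz function \cite{Ri}, in the time-integrated form of \cite{EJ}. Hele-Shaw flows with corners were studied in \cite{KLV}, flows driven by prescribed multipoles in \cite{EEK}, and hypergeometric self-similar flows in wedges in \cite{Tu,AMZ}. The proof has three parts.

(i) \underline{The shape of the tip}. We choose the valley so that, at all times, the derivative of the conformal map is a combination of two Legendre functions with bounded even coefficients. This leaves a nondegenerate cusp as the only possible singularity. If a very small bump is added at the tip, the sides must meet before the cusp forms.

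(ii) \underline{A model with a control}. We let $\gamma$ depend on time and choose it so that the tip rises at a prescribed small speed. The area argument above then becomes rigorous.

(iii) \underline{Removal of the control}. We show that distant blobs of density, evolving freely, can imitate any function $\gamma(t)$ in $C^1$. This gives the splash. The cusp needs in addition a shooting argument in one parameter.

\subsection{Organization of the paper}
Section \ref{sec:prelim} contains the conformal formulation, the local theory and the proof of \eqref{slope}. Section \ref{sec:tip} describes the tip, and Section \ref{sec:far} the distant density. The a priori estimates are in Section \ref{sec:apriori}, and the main theorems are proved in Section \ref{sec:proof}. Two appendices contain facts on Legendre functions and an approximation lemma.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
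We write $\HH=\{\Re s>0\}$, with boundary points $s=i\xi$. The disc of radius $r$ about $0$ is $B_r$, and $B_r^+=B_r\cap\HH$. Vectors are identified with complex numbers, and $dz$ is area measure. Dots are time derivatives. The Hilbert transform is $\Hi$, and $\Lambda=\Hi\p_\xi=|\p_\xi|$. We set
\[
\|h\|_{Z^j}=\sum_{i\le j}\|\langle\xi\rangle^i\p_\xi^ih\|_{L^2(\R)},\qquad Y=\xi\p_\xi .
\]
Since $\Hi$ commutes with $\p_\xi$ and $Y$, it is bounded on $Z^j$. We will use the identity of \cite{CC},
\begin{equation}\label{CC}
\int\fa\,\phi\Lambda\phi=\frac12\int\phi^2\Lambda\fa+\frac1{2\pi}\iint\fa(\xi)\frac{(\phi(\xi)-\phi(\xi'))^2}{(\xi-\xi')^2},
\end{equation}
together with $\|\Lambda\fa\|_{L^\infty}\le C\|\fa_\xi\|_{H^1}$.

\subsection{Conformal formulation}
In the falling coordinate $z=-(y+\gamma t)+ix$, gravity points along the positive real axis. Writing again $u$ for the velocity in this frame, we have
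\begin{equation}\label{fall}
u=-\nabla p+g,\quad \di u=0,\quad \p_tg+u\cdot\nabla g=0,\quad p|_{\p\Omega}=0,\quad \nabla p\to\gamma\ \text{ at infinity}.
\end{equation}
This system also makes sense when $\gamma$ depends on $t$. We then call it the \emph{driven problem}.

Let $W(\cdot,t):\HH\to\Omega(t)$ be conformal with $W'\to1$ at infinity. On the boundary $W'=e^{\Hi\theta+i\theta}$. Put $G=g\circ W$ and $P=p\circ W$. Then
\begin{equation}\label{P}
\Delta P=\di(G\overline{W'})=\nabla G\cdot\overline{W'},\qquad P|_{\p\HH}=0,\qquad \nabla P-\gamma\in L^2,\qquad A=\p_{\Re s}P|_{\p\HH}.
\end{equation}
The pulled back velocity is $U=|W'|^{-2}(G\overline{W'}-\nabla P)$. Define
\[
\fa=A|W'|^{-2},\qquad \fn=-\Re U|_{\p\HH}=\fa-Ge^{-\Hi\theta}\cos\theta,
\]
and let $F$ be the holomorphic function with boundary values $\fn-i\Hi(\fn-\gamma)$. The evolution is
\begin{equation}\label{evol}
\dot W=-W'F,\qquad \p_tG+(U+F)\cdot\nabla G=0,
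\end{equation}
and $U+F$ is tangent to $\p\HH$. The first equation gives $\theta_t=\fn\Lambda\theta+\Hi(\fn-\gamma)\theta_\xi+\fn_\xi$, that is,
\begin{equation}\label{theta}
\theta_t+\fa\Lambda\theta-\fb\,\theta_\xi=A_\xi e^{-2\Hi\theta}-G_\xi e^{-\Hi\theta}\cos\theta,\qquad
\fb=\Hi(\fn-\gamma)+Ge^{-\Hi\theta}\sin\theta .
\end{equation}
These equations do not require $W$ to be injective.

We say that $g$ is \emph{submerged} if it has compact support in the fluid. This property is preserved by the flow. For such $g$, the function $G$ vanishes near $\p\HH$, and $\Omega(t)$ increases when $A>0$. If $W$ is injective, with inverse $\zeta$, then $\p_t\zeta=F\circ\zeta$, and the Poisson kernel gives
\begin{equation}\label{A}
A(\xi)=\gamma+\frac1\pi\Re\int g(z)\,\p_z\frac1{\zeta(z)-i\xi}\,dz .
\end{equation}
A solution is \emph{symmetric} if $W(\bar s)=\overline{W(s)}$ and $g(\bar z)=g(z)$. If it is also submerged, then
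\begin{equation}\label{sym}
F(s)=\frac1\pi\int_\R\frac{s\,\fa(\xi)}{s^2+\xi^2}\,d\xi,\qquad
A(\xi)-A(0)=-\frac1\pi\int g\,\p_z\frac{\xi^2}{\zeta(\zeta^2+\xi^2)}\,dz .
\end{equation}
In that case we write
\[
\beta=W'(0)>0,\qquad \lambda=A(0)/\beta=-\dot W(0),
\]
so that $\lambda$ is the upward speed of the tip $W(0)$.

By the mean value property, a radial bump $g\ge0$ centered at a real point $z_0$ acts in \eqref{A} as a point mass. Its contribution to $A(\xi)-A(0)$ is a positive multiple of
\begin{equation}\label{bump}
1-\Re\frac1{(1-iX)^2}=\frac{X^2(3+X^2)}{(1+X^2)^2},\qquad X=\frac{\xi}{\zeta(z_0)} .
\end{equation}

\subsection{Local theory}
The theorem of \cite{LN} concerns graphs and small $g$, so we need a variant. Let $X^k=H^{k-1}(\R)\times H^k(\HH)$.

\begin{prop}\label{prop:local}
Let $k\ge3$. Let $\gamma(t)$ be a given continuous function, or let it be determined by the condition $A(0,t)=v|W'(0,t)|$ with $v>0$ fixed. If $(\theta,G)|_{t=0}\in X^k$ and $\inf A>0$ initially, there is a unique local solution with $(\theta,G)\in L_t^\infty X^k$ and $\theta\in L^2_tH^{k-1/2}$. It continues as long as $\|(\theta,G)\|_{X^3}$ and $1/\inf A$ stay bounded. If $k=4$ and the solution exists on $[0,T]$, then data close in $X^4$ give solutions on $[0,T]$ that are close in $C([0,T];X^3)$.
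\end{prop}

\begin{proof}
Constants depend on the $X^3$ norm, on $1/\inf A$ and on $|\gamma|$. The energy estimate and half-plane regularity for \eqref{P}, the trace theorem and the tame product rule give
\begin{gather*}
\|\nabla P-\gamma\|_{H^k}+\|A-\gamma\|_{H^{k-1/2}}+\|\fa-\gamma\|_{H^{k-1}}+\|\fb\|_{H^{k-1}}\le C\|(\theta,G)\|_{X^k},\\
\|U+F\|_{W^{1,\infty}}\le C,\qquad \|\nabla(U+F)\|_{H^{k-1}}\le C\big(\|\theta\|_{H^{k-1/2}}+\|G\|_{H^k}\big).
\end{gather*}
In particular the right side of \eqref{theta} is bounded in $H^{k-3/2}$ by $C\|(\theta,G)\|_{X^k}$. Differentiate \eqref{theta} up to $k-1$ times and use \eqref{CC}. Differentiate the transport equation up to $k$ times and use that $U+F$ is tangent to the boundary. This yields
\begin{align*}
\tfrac d{dt}\|\theta\|_{H^{k-1}}^2+c\|\theta\|_{H^{k-1/2}}^2&\le C\|(\theta,G)\|_{X^k}^2,\\
\tfrac d{dt}\|G\|_{H^k}^2&\le C\big(\|\theta\|_{H^{k-1/2}}+\|G\|_{H^k}\big)\|G\|_{H^k}.
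\end{align*}
The sum closes by Young's inequality, and it is linear in the top norm.

Next let $\tilde\theta,\tilde G,\dots$ be the differences between two solutions bounded in $X^3$. The quantities $\|\tilde A_\xi\|_{H^{1/2}}$, $\|\tilde\fa\|_{\R+H^1}$, $\|\tilde\fb\|_{H^1}$ and $|\tilde\gamma|$ are at most $C\|(\tilde\theta,\tilde G)\|_{X^2}$. Also
\[
\|\tilde U+\tilde F\|_{L^\infty}+\|\nabla(\tilde U+\tilde F)\|_{H^1}\le C\big(\|\tilde\theta\|_{H^{3/2}}+\|\tilde G\|_{H^2}\big).
\]
Hence the two differential inequalities hold for the difference, with $k=2$. This gives uniqueness. With the bound in $X^4$ and interpolation, it also gives the last statement.

For existence, solve the linear parabolic equation for $\theta^{n+1}$ and the linear transport equation for $G^{n+1}$, with $\fa$, $\fb$, $U+F$ and the right side computed from $(\theta^n,G^n)$. The field $U+F$ is tangent to $\p\HH$ by construction. On a short time interval the estimates above bound the iterates, keep $\inf A$ positive, and give a contraction in the norm $\|(\theta,G)\|_{L^\infty_tX^2}+\|\theta\|_{L^2_tH^{3/2}}$.
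\end{proof}

The conformal data depend continuously on the physical data. Indeed, the height $y(\xi)$ of the surface solves $y=f(\xi+\Hi y)$, and the map $(f,y)\mapsto y-f(\xi+\Hi y)$ is $C^1$ from $H^6\times H^4$ to $H^4$. Its linearization in $y$ prescribes $\Re(\tilde W/W')$ on $\p\HH$ for the variation $\tilde W$, so it is invertible. By the implicit function theorem, $(f_0,g_0)\mapsto(\theta,G)$ is continuous from $H^6(\R)\times H^6(\R^2)$ to $X^4$ near smooth compactly supported data.

\subsection{Proof of the inequality \eqref{slope}}
This is a nonlinear maximum principle in the spirit of \cite{CV}. Suppose that $0<\Theta\le\pi/4$ and, without loss of generality, that $\theta(\xi_0)=\Theta$. Let $E=\|A_{\xi\xi}\|_{L^\infty}$ and $\omega=\Lambda\theta(\xi_0)>0$. Since $A\ge0$, we have $|A_\xi|^2\le2EA$. So \eqref{theta} gives, at $\xi_0$,
\[
\theta_t\le\frac{\sqrt{2EA}-A\omega}{|W'|^2}\le\frac{E}{2\omega|W'|^2}.
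\]
The harmonic function $h=-\Im(e^{-2i\Theta}W'^2)=|W'|^2\sin2(\Theta-\arg W')$ is nonnegative, because $4\Theta\le\pi$. It vanishes at $i\xi_0$, where its inner normal derivative is $2\omega|W'|^2$. By the Poisson formula this derivative is at least $h(i\xi_0+R)/R$ for every $R>0$. Now
\begin{equation}\label{logW}
|\log W'(s)|\le C\|\theta\|_{L^2}(\Re s)^{-1/2}.
\end{equation}
Take $R=C'\|\theta\|_{L^2}^2\Theta^{-2}$ with $C'$ large. Then $|\log W'|\le\Theta/4$ at $i\xi_0+R$, so $h\ge c\Theta$ there. Hence $\theta_t(\xi_0)\le CE\|\theta\|_{L^2}^2\Theta^{-3}$, which proves \eqref{slope}.\qed

\section{The surface near the tip}\label{sec:tip}

\subsection{The initial surfaces}
Fix $\nu\in(1/2,1)$ with $\tan(\pi\nu/2)<L$. Fix an even, compactly supported $f_*\ge0$ with Lipschitz constant less than $L$, smooth away from $0$, and equal to $\tan(\pi\nu/2)|x|$ for $|x|\le2$. Let $W_*$ be the symmetric conformal map onto the region below its graph. By reflection, $W_*^{1/(1+\nu)}$ extends to an odd conformal map near $0$. So there is $r_0\in(0,1)$ such that
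\begin{equation}\label{Wstar}
|W_*|\le\tfrac14,\qquad W_*'(s)=a_*(s)s^\nu\qquad\text{in }B_{r_0}^+,
\end{equation}
with $a_*$ even and holomorphic in $B_{r_0}$, and $a_*(0)>0$.

Let $N_\alpha=P_\alpha/P_\alpha(0)$ be the normalized Legendre function; see Appendix \ref{app:leg}. A function $V$ on a disc slit along $(-\infty,-\sigma]$ is said to be \emph{of type $\pm$} if
\[
V(-s+i0)-V(-s-i0)=\pm2i\sin(\pi\nu)V(s)\qquad\text{for }s>\sigma .
\]
Both $N_\nu(s/\sigma)$ and $N_{1-\nu}(s/\sigma)$ are of type $+$. For small $\eps>0$ and $0\le\delta\le\delta_0(\eps)$, put
\[
Q(s)=\eps^\nu\int_\eps^sN_\nu(s'/\eps)\,ds',\qquad
Q_\delta(s)=Q(s)+\delta^{9/4}\,\frac{s^2-\eps^2}{s^2-\delta^2}\Big(sQ'(s)-\frac{\delta Q'(\delta)}{Q(\delta)}Q(s)\Big),
\]
with $Q_0=Q$. The functions $Q$, $sQ'$ and $Q_\delta$ are of type $-$, with $\sigma=\eps$. The function $Q_\delta$ vanishes at $\eps$, is bounded near $-\eps$, and is regular at $\delta$. If $\delta>0$ it has a simple pole at $-\delta$, with residue $-(1+o(1))\eps^{2+\nu}\delta^{9/4}$.

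By Lemma \ref{lem:leg}, $|\arg Q'|\le\pi\nu/2$ in $\overline\HH$. Moreover $Q_\delta'/Q'=1+O_\eps(\delta^{1/4})$ there. Hence $Q_\delta$ maps $\HH$ onto the region below the graph of a smooth even function $\varphi$, of slope less than $L$. As $\eps\to0$, with $\delta_0(\eps)$ small, $\varphi\to f_*$ uniformly on $[-2,2]$ and smoothly away from $0$. Our initial surface is
\[
f_0=f_*+\chi_0(\varphi-f_*),
\]
where $\chi_0\in C_c^\infty(-2,2)$ is an even cutoff equal to $1$ on $[-1,1]$. For small $\eps$, $f_0\in C_c^\infty$ has slope less than $L$. We use $\delta=0$ for the cusp and $\delta>0$ for the splash.

Let $\Omega_0$ be the initial domain and $W_0$ its symmetric conformal map. As $\eps\to0$, $W_0\to W_*$ uniformly, and smoothly up to the boundary away from $0$. The map $Q_\delta^{-1}\circ W_0$ extends by reflection to a bounded odd function on a fixed disc. Therefore
\begin{equation}\label{sigma0}
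W_0^{-1}(0)\ge c\eps,\qquad |W_0(0)|=|Q_\delta(0)|\le C\eps^{1+\nu}.
\end{equation}

\subsection{The Schwarz function}
The function $S_0(z)=Q_\delta(-Q_\delta^{-1}(z))$ equals $\bar z$ on $\p\Omega_0\cap B_1$. It jumps by $2i\sin(\pi\nu)z$ across the positive real axis. Hence, in $\Omega_0\cap B_1$, it has the form
\begin{equation}\label{S}
S(z)=-\frac{\sin\pi\nu}\pi\,z\log(-z)+\frac m{z-z_1}+h(z),
\end{equation}
with $h$ holomorphic and bounded independently of $\eps$ and $\delta$. Here $m=0$ if $\delta=0$. If $\delta>0$, then $z_1=Q_\delta(\delta)$ and, with constants depending on $\eps$,
\begin{equation}\label{m}
m>0,\qquad m\asymp\delta^{9/4},\qquad \dist(z_1,\p\Omega_0)\asymp z_1-W_0(0)\asymp\delta .
\end{equation}

\begin{lemm}\label{lem:schwarz}
Consider a smooth embedded solution of the driven problem on $[0,t]$, $t\le1$, starting from $\Omega_0$. Assume that $g$ is submerged and vanishes in $B_2$, that $A>0$, and that $|p|\le C_0$ in $B_2$. Then there is a function \eqref{S} on $\Omega(t)\cap B_1$, with the same $m$ and $z_1$, which equals $\bar z$ on $\p\Omega(t)\cap B_1$. Its part $h$ is holomorphic and satisfies $|h|\le C_1=C_1(C_0)$.
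\end{lemm}

\begin{proof}
Extend $p$ by zero and let $w=\int_0^tp\,dt'$. The kinematic condition reads $\p_t1_{\Omega}=\Delta p$ in $B_2$. So $\Delta w=1_{\Omega(t)\setminus\Omega_0}$, and $w$ is bounded in $C^1(\overline{B_1})$. Also $\nabla w=0$ outside $\Omega(t)$. Set $S=S_0-4\p_zw$ in $\Omega_0$ and $S=\bar z-4\p_zw$ in $\overline{\Omega(t)}\setminus\Omega_0$. The corresponding $h$ is bounded and continuous, and it is holomorphic off $\p\Omega_0$. It is holomorphic by Morera's theorem.
\end{proof}

For a symmetric solution with $W(B_{r_0}^+)\subset B_1$, the formula $W(-s)=S(W(s))$ continues $W$ to $B_{r_0}\setminus(-r_0,-\sigma]$, where $\sigma=W^{-1}(0)$. If $\delta>0$ there is one simple pole, at $-\sigma_1$, where $\sigma_1=W^{-1}(z_1)$.

\subsection{The valley without a bump}

\begin{lemm}\label{lem:tip}
Given $C_1$, there are $r\in(0,r_0/8)$ and $\eta_0,c,C>0$ with the following property. Let $W$ be symmetric and holomorphic in $B_{r_0}\setminus(-r_0,-\sigma]$, where $0<\sigma<r_0$ and $W(\sigma)=0$. Assume that in $B_{r_0}^+$:
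\begin{itemize}
\item $W$ is injective, $|W|\le1$, and $|W-W_*|\le\eta_0$ for $|s|>r_0/2$;
\item $W(-s)+\frac{\sin\pi\nu}\pi W(s)\log(-W(s))$ is holomorphic and bounded by $C_1$.
\end{itemize}
Then $0\le\beta\le\frac13$ and $|W|\le\frac13$ in $B_r^+$, where $\beta=W'(0)$. Moreover
\begin{gather}
\Re W'(i\xi)\ge c(\beta+\xi^2),\qquad \Im W'(i\xi)\ge c\,\xi\qquad(0\le\xi\le2r),\label{tip1}\\
|W(0)|\ge c\,\sigma(\beta+\sigma^\nu),\qquad |W'|\le C(\beta+\sigma^\nu)\ \text{ in }B_{\sigma/2}.\label{tip2}
\end{gather}
\end{lemm}

\begin{proof}
The function $W$ is uniformly bounded in the slit disc. So as $\eta_0\to0$, Vitali's theorem gives $W\to W_*$ locally uniformly in $B_{r_0}\setminus(-r_0,0]$, and $\sigma\to0$. Injectivity gives $\beta\ge0$. By the second hypothesis, $W'$ is of type $+$, grows at most logarithmically at $-\sigma$, and is uniformly bounded on $|s|=r_0/2$.

Write $[V_1,V_2](s)=V_1(s)V_2(-s)-V_1(-s)V_2(s)$. If $V_1$ and $V_2$ are of type $+$ with logarithmic growth, the jumps cancel and the singularities at $\pm\sigma$ are removable. Thus $[V_1,V_2]$ is odd and holomorphic in the whole disc. Let $n_\alpha(s)=\sigma^\alpha N_\alpha(s/\sigma)$. The function $[n_\nu,n_{1-\nu}]$ is entire and $O(|s|)$. It therefore equals $c_0s$, where $c_0=2(N_\nu'(0)-N_{1-\nu}'(0))>0$. Consequently
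\begin{equation}\label{decomp}
W'=a\,n_\nu+b\,n_{1-\nu},\qquad a=\frac{[W',n_{1-\nu}]}{c_0s},\qquad b=\frac{[n_\nu,W']}{c_0s}.
\end{equation}
The functions $a$ and $b$ are even, real on both axes, and uniformly bounded in $B_{r_0/2}$ by the maximum principle. Since $n_\alpha\to c_\alpha s^\alpha$, \eqref{Wstar} shows that $a\to a_*/c_\nu$ and $b\to0$. In particular $W'\to W_*'$ uniformly in $B_{r_0/4}^+$. This gives the bounds on $\beta$ and $|W|$.

For small $r$ we have $a\asymp1$ on both axes in $\overline{B_{2r}}$, and $b/a=b(0)/a(0)+O(s^2)$. So \eqref{decomp} becomes
\begin{equation}\label{decomp2}
\frac{W'(s)}{a(s)}=\sigma^\nu(N_\nu-N_{1-\nu})(s/\sigma)+\frac\beta{a(0)}N_{1-\nu}(s/\sigma)+O\big(|s|^2(\sigma+|s|)^{1-\nu}\big)
\end{equation}
in $\overline{B_{2r}^+}\cup B_{\sigma/2}$. Take $s=i\xi$ and use Lemma \ref{lem:leg}. The first term has real part at least $c\xi^2(\sigma+\xi)^{\nu-2}$ and imaginary part at least $c\xi(\sigma+\xi)^{\nu-1}$. The second has real part at least $c\beta$ and nonnegative imaginary part. The error is absorbed when $r$ and $\sigma$ are small, and \eqref{tip1} follows. Integrating \eqref{decomp2} over $[0,\sigma]$ gives the first part of \eqref{tip2}. The second part is immediate.
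\end{proof}

\subsection{The valley with a bump}

\begin{lemm}\label{lem:bump}
Fix $\eps$, and let $\delta>0$ be small. Let $W$ be the symmetric conformal map onto a domain $\Omega\supset\Omega_0$ with smooth embedded boundary. Assume that $W$ satisfies the first hypothesis of Lemma \ref{lem:tip}, and that $\Omega$ has a Schwarz function \eqref{S} with $|h|\le C_1$. Assume also that $\sigma\ge c\eps$ and $|W(0)-W_0(0)|\le2\delta$. Then $\beta\le\frac12$, $|W|\le\frac12$ in $B_r^+$, and \eqref{tip2} holds with $B_{\sigma/2}^+$ in place of $B_{\sigma/2}$. Moreover
\begin{gather}
|W'(i\xi)|\ge c(\beta+|\xi|),\qquad|\theta(\xi)|\le\tfrac{3\pi}4\qquad(|\xi|\le2r),\label{tip3}\\
\beta\ge c_\eps\,\delta^{3/4}.\label{betalow}
\end{gather}
The constants in \eqref{tip2} and \eqref{tip3} do not depend on $\eps$.
\end{lemm}

\begin{proof}
In this proof, $C$, $c_\eps$ and $\asymp$ may depend on $\eps$. By \eqref{m} and the hypotheses, $\dist(z_1,\p\Omega)\asymp\delta$. Koebe's theorems give $\sigma_1W'(\sigma_1)\asymp\delta$ and $\sigma_1\le CW'(\sigma_1)$. Hence $\sigma_1\le C\sqrt\delta$. Write
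\[
W=\tilde W-\frac R{s+\sigma_1},\qquad R=\frac m{W'(\sigma_1)}\asymp\delta^{5/4}\sigma_1,
\]
so that $\tilde W$ has no pole. The function $\frac m{W(s)-z_1}-\frac R{s-\sigma_1}$ is holomorphic in $\HH$, and it is $O(\delta^{5/4})$ by the maximum principle. So $\tilde W$ is uniformly bounded in the slit disc, and each of its limits as $\delta\to0$ satisfies the hypotheses of Lemma \ref{lem:tip}. Since $\sigma\ge c\eps$, the convergence holds with all derivatives on $[-2ir,2ir]$. The real part of $\tilde W'(i\xi)$ is even and its imaginary part is odd. Hence \eqref{tip1} for the limits implies, for small $\delta$ and $0\le\xi\le2r$,
\begin{equation}\label{tildeW}
\Im\tilde W'(i\xi)\ge c\,\xi,\qquad \Re\big(\tilde W'(i\xi)-\tilde W'(0)\big)\ge-(1-c)\max\{\tilde W'(0),0\},
\end{equation}
with $c\in(0,1)$ independent of $\eps$. For the second inequality, use uniform convergence when the limit has $\beta>0$, and $C^2$ convergence when it has $\beta=0$.

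Now $\beta=\tilde W'(0)+R/\sigma_1^2$, so $W'(\sigma_1)\le\beta+C\sigma_1$. Since $R/\sigma_1^2\asymp\delta^{1/4}W'(\sigma_1)$, we obtain
\[
c_\eps\delta^{3/4}\le R/\sigma_1^2\le C\delta^{1/4}(\beta+\sigma_1).
\]
Thus the polar term tends to $0$ in $C^1(\overline\HH)$, and the first assertions follow from Lemma \ref{lem:tip}. Also
\[
W'(i\xi)=\beta+\tilde W'(i\xi)-\tilde W'(0)+O\big(\delta^{1/4}(\beta+|\xi|)\big),
\]
which with \eqref{tildeW} gives \eqref{tip3}. Finally, a symmetric embedded curve satisfies $\Im W(i\xi)>0$ for $\xi>0$. At $\xi=\sigma_1$ this reads
\[
0<\frac{\Im W(i\sigma_1)}{\sigma_1}=\beta-\frac R{2\sigma_1^2}+O(\sigma_1^2).
\]
Since $\sigma_1^2\le C\delta$, \eqref{betalow} follows.
\end{proof}

\section{The distant density}\label{sec:far}

Consider the symmetric, smooth, compactly supported solutions $G$ of the IPM equation in the whole plane that have mean zero and exist on $[0,1]$. To each we attach the moment
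\[
\mathcal E(t)=\int G(z,t)\Re z\,dz .
\]
By Lemma \ref{lem:dense}, the span $\mathcal V$ of these functions is dense in $C^1[0,1]$.

Let $\Gamma=\sum_jc_j\mathcal E_j\in\mathcal V$, with corresponding solutions $G_j$. Choose points $\omega_j$ with distinct moduli less than $\frac14$, with $\frac\pi8<\arg\omega_j<\frac\pi4$, and with $\frac4\pi\Re\omega_j^{-3}=c_j$. When $(c_j)$ ranges over a compact set, the moduli can be fixed and the arguments can be chosen continuously. Next let $\Phi\ge0$ satisfy
\[
\int\Phi(z)z^{-2}\,dz=\pi,\qquad\|\Phi\|_{L^\infty}\le\mu/4 .
\]
We take for $\Phi$ a sum of $N$ radial bumps with centers $4^i$, radii $4^i/3$ and heights of order $1/N$, where $1\le i\le N$ and $N$ is large. For large $D$, put $\ell=D^{3/4}$, $M=D^{4/5}$ and
\begin{equation}\label{far}
\begin{aligned}
g\fr_0&=\ell\sum_j\Big[G_j\Big(\frac{z-D\omega_j}\ell,0\Big)+G_j\Big(\frac{z-D\bar\omega_j}\ell,0\Big)\Big]+M_0\Phi\Big(\frac zD\Big)+M\Phi\Big(\frac z{D^2}\Big),\\
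\gamma&=M_0+M .
\end{aligned}
\end{equation}
The first group of terms produces $\Gamma$. The second keeps the Rayleigh--Taylor condition far from the origin. The third makes the density nearly constant, since $\|g_0\fr\|_{L^\infty}\le\gamma\mu/4$ for large $D$.

Suppose that $g=g\nr+g\fr$, each part being transported by the flow. Let $P\fr$ and $A\fr$ be the contributions of $\gamma$ and $g\fr$ to $P$ and $A$, and let $A\nr=A-A\fr$. We set $\gef(t)=A\fr(0,t)$.

\begin{lemm}\label{lem:far}
Let $M_0$ be large, depending on $\Phi$, $G_j$ and $\omega_j$. Consider smooth symmetric embedded solutions on a subinterval $[0,T]$ of $[0,1]$, with $\gamma$ and $g_0\fr$ as in \eqref{far}. Assume that $\|\theta\|_{L^2}+|W(1)|+\|g\nr\|_{L^2}\le C_2$ and $\supp g\nr\subset B_6$. Then, as $D\to\infty$, uniformly over these solutions and over $(c_j)$ in a compact set:
\begin{enumerate}
\item[(i)] $\gef\to\Gamma$ uniformly, and $P\fr-\gef\Re s\to0$ in $C^\infty_{\rm loc}(\overline\HH)$;
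\item[(ii)] $A\fr\ge\gef$ and $\|\p_\xi A\fr\|_{Z^2}\to0$;
\item[(iii)] if $|F(s)|\le C_2|s|^{1/2}$ for $|s|\ge1$, then $\dot\gamma_{\rm eff}\to\dot\Gamma$ uniformly.
\end{enumerate}
For each large $D$, $g\fr\circ W$ stays bounded in $H^3$ and supported in a fixed compact subset of $\HH$.
\end{lemm}

\begin{proof}
By \eqref{logW}, we have $\zeta(z)=z+O(|z|^{1/2})$ for large $z$ with $|\arg z|\le\pi/3$, with the corresponding bounds for derivatives. The Green function of $\Omega$ is
\[
\frac1{2\pi}\log\Big|\frac{\zeta(z)+\overline{\zeta(z')}}{\zeta(z)-\zeta(z')}\Big| .
\]
In this sector, for $|z|\asymp|z'|\asymp R$, it differs from the Green function of the plane by a function whose derivatives of order $k\ge1$ are $O(R^{-k})$.

\emph{Motion of the pieces.} Undo the scaling of each piece in \eqref{far}. Assume for the moment that the results stay within a small fixed distance in $H^3$ of $G_j(t)$ and $\Phi$, respectively, and that their supports stay close to those of these functions.

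The velocity on the last piece is $O(M)$, with scale-invariant bounds on derivatives. So its rescaled form changes by $O(M/D^2)$. By \eqref{A} and the normalization of $\Phi$, this piece and the part $M$ of $\gamma$ together contribute $O(M/D)$ to $A(0)$. Their contribution to $P$ is harmonic in $B_{cD^2}$ after odd reflection, with second derivatives $O(M/D^2)$. So they contribute $O(M/D)=o(1)$ to $\nabla P$ for $|s|\le CD$.

Each piece built on $G_j$ keeps mean zero and has first moments $O(\ell^4)=O(D^3)$. Therefore, on every piece at distance $\asymp D$, the velocity is the sum of the velocity that this piece generates in the whole plane and of a harmonic field that is $O(1)$ in a neighborhood of radius $cD$. After rescaling, the pieces built on $G_j$ solve the IPM equation with an additional smooth divergence free drift $O(1/\ell)$. The piece $M_0\Phi$ moves with speed $O(1/D)$. By the $H^3$ energy estimate for the difference, all the rescaled pieces converge to $G_j(t)$ and $\Phi$, and so do their flows. This closes the temporary assumption.

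\emph{Their effect.} In \eqref{A}, expand the kernel around $D\omega_j$. The constant term gives $0$, and the remainder gives $O(\ell^5/D^4)=o(1)$. At $\xi=0$ the linear term gives $\frac2\pi\mathcal E_j(t)\Re\omega_j^{-3}+o(1)$, and the mirror piece gives the same. The pieces built on $\Phi$ cancel $\gamma$ up to $o(1)$. Thus $\gef\to\Gamma$. The rest of (i) holds because $P\fr$ is harmonic in $B_{cD}$ after odd reflection, with bounded gradient.

Let $X=\xi/D$. By \eqref{sym}, the pieces built on $G_j$ contribute $O(X^2/(1+X^2))$ to $A(\xi)-A(0)$, with a constant independent of $M_0$. By \eqref{sym} and \eqref{bump}, the second piece contributes at least $cM_0X^2/(1+X^2)$, and the last piece contributes a nonnegative amount. So $A\fr\ge\gef$ if $M_0$ is large. Scaling gives $\|\p_\xi A\fr\|_{Z^2}\le C(D^{-1/2}+M/D)$.

For (iii), differentiate \eqref{A} at $\xi=0$. Each transported piece $g$ contributes
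\begin{equation}\label{Adot}
\frac1\pi\Re\int g\,\Big(u\,\p_z^2\frac1\zeta-\p_z\frac{F\circ\zeta}{\zeta^2}\Big)dz .
\end{equation}
For a piece built on $G_j$, its own velocity gives $\frac2\pi\dot{\mathcal E}_j\Re\omega_j^{-3}+o(1)$. The harmonic field gives $O(\ell^3/D^3)$, and the term with $F$ gives $O(D^{-1/2})$ because the mean is zero. The other two pieces give $O(D^{-1/2})$ and $O(M/D)$.
\end{proof}

\section{A priori estimates}\label{sec:apriori}

Fix a smooth radial bump $g_*\ge0$, not identically zero, supported in the disc of radius $1$ about $z=4$. Put
\[
v=\eps^2\ \text{ if }\delta=0,\qquad v=\delta\le\eps^2\ \text{ if }\delta>0 .
\]
We consider two kinds of symmetric solutions starting from $\Omega_0$, with $g_0\nr=g_*$.
\begin{itemize}
\item The \emph{model solution} solves the driven problem with $g\fr=0$, and $\gamma(t)$ is determined by $\lambda\equiv v$. We write $\gamma_*(t)$ for this function. Here $\gef=\gamma_*$.
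\item A \emph{free solution} has the constant $\gamma$ and the distant density of \eqref{far}. It solves the original problem. We always take $D$ large, depending on all other parameters.
\end{itemize}
The \emph{exit time} $T$ of such a solution is the supremum of the times up to which it is smooth and embedded, with $\inf A>0$ and $0<\lambda<2v$. Let $\chi$ be an even cutoff that vanishes for $|\xi|\le r/2$ and equals $1$ for $|\xi|\ge r$.

\begin{prop}\label{prop:apriori}
Let $\eps$ be small and $0\le\delta\le\delta_0(\eps)$. For the model solution and for free solutions,
\begin{equation}\label{T}
T\le C\eps^{2\nu-1}.
\end{equation}
On $[0,T)$ the conclusions of Lemma \ref{lem:tip} (if $\delta=0$) or of Lemma \ref{lem:bump} (if $\delta>0$) hold, with $\sigma\asymp\eps$. Moreover $|\theta|\le\frac\pi2-c$ for $|\xi|\ge r$, and
\begin{gather}
A(\xi)\ge A(0)+c\,\frac{\xi^2}{1+\xi^2},\qquad\|A_\xi\|_{Z^2}\le C,\label{Abd}\\
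\|\chi\theta\|_{Z^2}+\|g\nr\|_{H^4}+\|\p_tg\nr\|_{H^3}\le C,\qquad |F|+|\dot W|\le C|s|^{1/2}\ \text{ for }|s|\ge r.\label{outer}
\end{gather}
The constants $c,C$ do not depend on $\eps$, $\delta$ or the distant density.
\end{prop}

\begin{proof}
Let $M_1\ge1$ bound $\|\chi\theta\|_{Z^2}$ at $t=0$. We argue by continuity on $[0,\min(T,T_0))$, assuming that
\begin{equation}\label{boot}
\begin{gathered}
\|\chi\theta\|_{Z^2}\le2M_1,\qquad\|\theta\|_{L^\infty}\le\pi,\qquad\beta\le1,\\
|W-W_*|\le\eta\langle s\rangle\ \text{ for }|s|\ge r,\qquad|W|\le\tfrac34\ \text{ for }|s|\le r,\\
\|g\nr-g_*\|_{H^3}\le\eta,\qquad\supp g\nr\subset\{|z-4|\le\tfrac32\}.
\end{gathered}
\end{equation}
Here we use the equivalent Hilbert norm on $Z^2$ built on $\p_\xi$ and $Y$. The constants are chosen in the order $C_1$, $r$, $\eta$, $M_1$, $T_0$, $\eps$. For small $\eps$, \eqref{boot} holds at $t=0$ with room to spare.

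\emph{Step 1: the pressure.} By \eqref{sym} and \eqref{bump}, $A\nr$ satisfies \eqref{Abd} when $\eta$ is small. Lemma \ref{lem:far} then gives \eqref{Abd} for $A$. Also $\gef=\lambda\beta-A\nr(0)$ is bounded, and $W^{-1}(B_2)$ is bounded. So $|p|\le C_0$ in $B_2$, with $C_0$ independent of $r$, $\eta$ and $M_1$. Near $\supp g\nr$, the velocity is the whole-plane velocity of $g\nr$ plus a bounded harmonic field. This gives the bounds on $g\nr$ in \eqref{outer}.

\emph{Step 2: the tip.} Lemma \ref{lem:schwarz} applies and fixes $C_1$. Since $\dot\sigma=F(\sigma)>0$, \eqref{sigma0} gives $\sigma\ge c\eps$. The tip moves by at most $2v$. Hence Lemma \ref{lem:tip} or Lemma \ref{lem:bump} applies. In both cases \eqref{tip3} holds. This improves the bounds on $\beta$, on $W$ in $B_r^+$, and on $\theta$ in $[-2r,2r]$. Since $A\le2v\beta+C\xi^2$, we also get
\begin{equation}\label{aL1}
\int_{-2r}^{2r}\fa\,d\xi\le C .
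\end{equation}
By Cauchy's estimates, all derivatives of $\theta$ and $\fa$ are bounded for $r/8\le|\xi|\le2r$.

\emph{Step 3: the rest of the surface.} Let $\chi_1$ be an even cutoff that vanishes for $|\xi|\le r/4$ and equals $1$ for $|\xi|\ge r/3$. Put $\vartheta=\chi\theta$, $\fa_1=\chi_1\fa\ge0$ and $\fb_1=\chi_1\fb$. By \eqref{theta},
\[
\vartheta_t+\fa_1\Lambda\vartheta-\fb_1\vartheta_\xi=\mathcal F:=\chi A_\xi e^{-2\Hi\theta}-\fb_1\chi'\theta+\fa_1[\Lambda,\chi]\theta .
\]
The values of $\theta$ and $\fa$ on $|\xi|\le r/8$ enter the coefficients only through smooth decaying kernels, and they are bounded in $L^1$. Also $A\le C\langle\xi\rangle^{1/2}$ by \eqref{Abd}, and $\fb$ is odd with $\fb_\xi=\Hi\fa_\xi$. Therefore
\[
\|\p_\xi\fa_1\|_{Z^1}+\|\p_\xi\fb_1\|_{Z^1}+\|\mathcal F\|_{Z^2}\le C .
\]
No bound on $\sup A$ is used here. Apply $\p_\xi^j$ and $Y^j$, $j\le2$, to the equation. For $Y^j$, write
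\[
\fa_1\Lambda=(\fa_1/\xi)\Hi Y,\qquad \fb_1\p_\xi=(\fb_1/\xi)Y .
\]
If $\mathfrak c$ is $\fa_1$ or $\fb_1$, then $Y(\mathfrak c/\xi)\in L^\infty$, and $Y^2(\mathfrak c/\xi)\in L^2$ by Hardy's inequality. Moreover $Y\vartheta$ and $\Hi Y\vartheta$ are bounded in $H^1\subset L^\infty$. So all commutators are bounded in $L^2$. With \eqref{CC} we obtain
\[
\tfrac d{dt}\|\vartheta\|_{Z^2}^2\le C .
\]
That the weighted norms are finite follows from the same computation, with difference quotients of dilations in place of $Y$. The equation also gives $\|\vartheta_t\|_{L^\infty}\le C$. By \eqref{sym} and \eqref{aL1}, we have $|F|\le C|s|^{1/2}$ for $|s|\ge r$, and $|W'|\le C$ there. This proves \eqref{outer}. For small $T_0$, independent of $\eps$, the remaining bounds in \eqref{boot} improve, and $|\theta|\le\frac\pi2-c$ for $|\xi|\ge r$.

\emph{Step 4: the life span.} We have $|W(0)|\le C\eps^{1+\nu}+2v\le C\eps^{1+\nu}$. So \eqref{tip2} gives $\sigma\le C\eps$ and $\beta\le C\eps^\nu$. It also shows that the arc $|\xi|\le c\eps$ of the surface lies in a disc $B$ of radius $C\eps^{1+\nu}$ about $0$. The domain increases, and the flux through this arc is $\int A\,d\xi$. By \eqref{Abd},
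\[
\frac d{dt}|\Omega(t)\cap B|\ge\int_{|\xi|\le c\eps}A\,d\xi\ge c\,\eps^3 .
\]
Since $|B|\le C\eps^{2+2\nu}$, we conclude that $\min(T,T_0)\le C\eps^{2\nu-1}$. As $\nu>\frac12$, this is less than $T_0$ for small $\eps$.
\end{proof}

From now on $\eps$ and $\delta$ are fixed. As long as $\beta$ is bounded below, Proposition \ref{prop:apriori} bounds $(\theta,G)$ in $X^3$, and $\inf A=\lambda\beta$. Suppose that $\lambda$ stays in a compact subset of $(0,2v)$ on $[0,T)$. Then Proposition \ref{prop:local} leaves only the following possibilities:
\begin{equation}\label{alt}
\begin{aligned}
&\text{if }\delta>0,\text{ the solution splashes at time }T;\\
&\text{if }\delta=0,\text{ the surface is a graph on }[0,T)\text{ and }\liminf_{t\to T}\beta=0 .
\end{aligned}
\end{equation}
The first line uses \eqref{betalow}, and the second uses \eqref{tip1}. In particular, \eqref{alt} holds for the model solution. We denote its exit time by $T_*$ and its function $\beta$ by $\beta_*$.

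\begin{lemm}\label{lem:conv}
Suppose that the model solution is smooth on $[0,t_1]$, though not necessarily embedded. Consider a sequence of free solutions with exit times $T_n$, with $D\to\infty$ fast enough, and with $\gef\to\gamma_*$ boundedly almost everywhere. Then, uniformly on $[0,\min(T_n,t_1))$, the maps $W$ converge locally uniformly in $\overline\HH$ to those of the model. The quantities $g\nr$, $\beta$ and $A\nr(0)$ converge as well.
\end{lemm}

\begin{proof}
By \eqref{outer} and the analytic bounds near the tip, a subsequence converges in the stated sense. As long as the limit has $\beta>0$, the angles $\theta$ are bounded in $Z^2$, and $\fa\le C\langle\xi\rangle^{1/2}$. By Lemma \ref{lem:far}(i) and dominated convergence in \eqref{sym}, the limit solves the driven problem with $\gamma=\gamma_*$ and $g\fr=0$, and it is bounded in $X^3$. It equals the model by the uniqueness estimate in Proposition \ref{prop:local}. In particular its $\beta$ stays positive.
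\end{proof}

\section{Singularity formation: proof of the main theorems}\label{sec:proof}

If $\rho(x,y,t)$ is a solution, so is $a\rho(x/b,y/b,at/b)$ in the dilated domain, for any $a,b>0$. For a free solution with $D$ large, $\|g_0\|_{L^\infty}\le\gamma\mu/4$. Taking $a=1/\gamma$ and $b$ large gives data that satisfy \eqref{data}. So it suffices to find free solutions with the stated singularities.

The integral in Theorem \ref{thm:slope} is invariant under these scalings. By Proposition \ref{prop:apriori} it is at most $C\eps^{2\nu-1}$ up to the exit time. The last assertion of that theorem therefore follows from the constructions below.

\subsection{Proof of Theorem \ref{thm:splash}}
Let $\delta>0$. Suppose that a submerged solution with $A>0$ splashes at time $T$. By Proposition \ref{prop:local} it continues a little longer as an immersed solution. The flow $\dot s=F(s,t)$ keeps $W$ constant and moves boundary points into $\HH$. So for $t>T$ close to $T$, the contact point has two preimages in $\HH$.

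Apply this to the model solution, and fix $t_1>T_*$ at which its map is not injective in $\HH$. Choose $\Gamma_n\in\mathcal V$ converging uniformly to $\gamma_*$ on $[0,t_1]$, and take the corresponding free solutions with $D$ large. By Lemma \ref{lem:conv} and Rouch\'e's theorem, $T_n\le t_1$ for large $n$. By the same lemma,
\[
\lambda=\frac{\gef+A\nr(0)}\beta\longrightarrow v\qquad\text{uniformly on }[0,T_n).
\]
So by \eqref{alt}, the free solution splashes at time $T_n$, with $\inf A>0$ on $[0,T_n]$.

Fix such a solution. Continue it to a time $t_2>T_n$ at which $W$ is not injective in $\HH$, keeping $\inf A>0$. By Proposition \ref{prop:local} and the remark after it, all data close in $H^6\times H^6$ give solutions on $[0,t_2]$ with $\inf A>0$ and with $W'$ uniformly close. By Rouch\'e's theorem their maps are not injective at time $t_2$, so their surfaces are not embedded then. Being embedded is an open condition, and it holds at $t=0$. The first time at which it fails is a splash.\qed

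\subsection{The equations at the tip}
Let $\delta=0$. Put $w_j=W^{(j)}(0)$ and $A_2=\frac12A_{\xi\xi}(0)$. We have $A(\xi)=\mathcal A(i\xi)$, where $\mathcal A$ is even, holomorphic and bounded near $0$. The boundary condition $\Re(\dot W\overline{W'})=-A$ continues analytically to
\begin{equation}\label{PG}
\dot W(s)W'(-s)+\dot W(-s)W'(s)=-2\mathcal A(s).
\end{equation}
On the half circle $|s|=c\eps$, $\Re s\ge0$, the functions $F$ and $1/W'$ are bounded, by \eqref{aL1} and \eqref{tip1}. So \eqref{PG} bounds $\dot W$ on the whole circle, and hence in $B_{c\eps}$. The bound may depend on $\eps$, but not on $\beta$. The terms of order $s^2$ in \eqref{PG} then give
\begin{equation}\label{betadot}
w_2\dot\beta=-A_2-\tfrac12\lambda w_3+O(\beta).
\end{equation}
In particular the model solution has a limit $(W,g)$ as $t\to T_*$, and this limit has $\beta=0$. We call it the \emph{terminal state}. By \eqref{tip1}, \eqref{tip2} and \eqref{Abd}, its coefficients satisfy
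\[
w_2^*\ge c,\qquad A_2^*\ge c,\qquad|w_3^*|\le C\eps^{\nu-2},
\]
with $c,C$ independent of $\eps$. Since $v=\eps^2$ and $\eps$ is small, the function
\[
\Psi(\lambda)=\frac{2A_2^*\lambda+\frac12w_3^*\lambda^2}{w_2^*}
\]
has $\Psi'>0$ on $[0,2v]$.

\begin{lemm}\label{lem:ode}
There is a constant $q$ with the following property. Take a sequence of solutions, each being the model or a free solution, with $D\to\infty$ fast enough. Evaluate them at times before their exit times. Suppose that $(W,g\nr)$ tends to the terminal state and that $\lambda\to\bar\lambda$. Then
\[
\dot\beta\to-\tfrac12\Psi'(\bar\lambda),\qquad\beta\dot\lambda-\dot\gamma_{\rm eff}\to q+\Psi(\bar\lambda).
\]
\end{lemm}

\begin{proof}
The first limit follows from \eqref{betadot}. For the second, write
\[
\fa=\frac{\lambda\beta}{|W'|^2}+\frac{A-A(0)}{|W'|^2}.
\]
Near $0$ we have $W'(i\xi)=\beta+iw_2\xi+O(\xi^2)$. So the first term converges to $\pi\bar\lambda/w_2^*$ times the Dirac mass at $0$. The second term is at most $C\langle\xi\rangle^{1/2}$, and it converges for $\xi\ne0$ to a function determined by the terminal state. By \eqref{sym},
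\[
F(s)\to F_*(s)+\frac{\bar\lambda}{w_2^*\,s}\qquad\text{locally uniformly in }\HH,
\]
with $F_*$ independent of the sequence. Since $\gef=\lambda\beta-A\nr(0)$, the limit of $u$ on $\supp g\nr$ is also independent of the sequence. Now apply \eqref{Adot} to $g\nr$. By \eqref{sym}, $A_2^*=-\frac1\pi\int g\,\p_z\zeta^{-3}\,dz$ in the terminal state. Therefore
\[
\frac d{dt}A\nr(0)\to q+\frac{\bar\lambda A_2^*}{w_2^*},
\]
where $q$ depends only on the terminal state. We conclude with the identity $\beta\dot\lambda=\dot\gamma_{\rm eff}+\frac d{dt}A\nr(0)-\lambda\dot\beta$.
\end{proof}

The model has $\dot\lambda=0$. So Lemma \ref{lem:ode} shows that $\gamma_*\in C^1[0,T_*]$, with
\begin{equation}\label{gammadot}
\dot\gamma_*(T_*)=-q-\Psi(v).
\end{equation}
We extend $\gamma_*$ to a function in $C^1[0,1]$.

\subsection{Proof of Theorem \ref{thm:cusp}}
\emph{Step 1: a family of free solutions.} Let $t_1<T_*$ be close to $T_*$. Let $\psi_n$ be smooth and nondecreasing, equal to $0$ for $t\le t_1-\frac1n$ and to $1$ for $t\ge t_1$. Approximate $\gamma_*$ and $\psi_n$ in $C^1[0,1]$ by elements of $\mathcal V$. By Lemma \ref{lem:far} and \eqref{outer}, we obtain free solutions whose data depend continuously on $\kappa\in[-1,1]$, and for which
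\[
\big\|\gef-\gamma_*-\tfrac34\kappa v\beta_*(t_1)\psi_n\big\|_{C^1}\le\tfrac1n
\]
up to their exit times $T_{n,\kappa}$. By Lemma \ref{lem:conv}, as $n\to\infty$ and uniformly in $\kappa$,
\[
\lambda=v+\tfrac34\kappa v\psi_n+o(1)\qquad\text{on }[0,\min(T_{n,\kappa},t_1)),
\]
and $\beta$ is bounded below there. Hence $T_{n,\kappa}>t_1$ for large $n$, and $\lambda(t_1)=v+\frac34\kappa v+o(1)$.

\emph{Step 2: the final interval.} Let $c_1=\frac14\min_{[0,2v]}\Psi'$ and $t_2=t_1+3\beta_*(t_1)/c_1$. We claim that, if $t_1$ is close enough to $T_*$ and then $n$ is large enough,
\begin{equation}\label{funnel}
\dot\beta\le-c_1,\qquad\text{and}\qquad(\lambda-v)\dot\lambda>0\ \text{ whenever }|\lambda-v|\ge\tfrac v2,
\end{equation}
for all $\kappa$ and all $t\in[t_1,\min(T_{n,\kappa},t_2))$.

Otherwise \eqref{funnel} fails along a sequence with $t_1\to T_*$, with $n\to\infty$ as fast as we wish, and with $\lambda\to\bar\lambda$. We have $t_2-t_1\to0$. So by Lemma \ref{lem:conv}, the bounds on time derivatives in \eqref{outer}, and Vitali's theorem, the states converge to the terminal state. Also $\dot\gamma_{\rm eff}\to\dot\gamma_*(T_*)$. Lemma \ref{lem:ode} and \eqref{gammadot} give
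\[
\dot\beta\to-\tfrac12\Psi'(\bar\lambda)\le-2c_1,\qquad\beta\dot\lambda\to\Psi(\bar\lambda)-\Psi(v).
\]
This is a contradiction, because $\Psi$ is strictly increasing. The claim is proved. Since $\beta(t_1)\le2\beta_*(t_1)$, it implies $T_{n,\kappa}<t_2$.

\emph{Step 3: shooting.} Fix such $t_1$ and $n$. Let $I_\pm$ be the set of $\kappa$ for which $\pm(\lambda-v)>v/2$ at some time in $[t_1,T_{n,\kappa})$. These sets are open in $[-1,1]$ by Proposition \ref{prop:local}. They are disjoint by \eqref{funnel}, and $\pm1\in I_\pm$ by Step 1. So some $\kappa$ lies in neither. For this $\kappa$, $\lambda$ stays in a compact subset of $(0,2v)$ up to $T=T_{n,\kappa}$. By \eqref{alt}, \eqref{funnel} and the bound on $\dot W$, the surface is a graph on $[0,T)$ and $\beta\asymp T-t$.

\emph{Step 4: conclusion.} On the surface, $\mathcal T=A/\Re W'$. Near $\xi=0$, both $A$ and $\Re W'$ are comparable to $\beta+\xi^2$. Elsewhere $A$ is bounded below and $W'$ is bounded. So $\inf\mathcal T>0$.

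Near the tip $|u|=|\mathcal A/W'|$. This is bounded on $\p B_{c\eps}^+$ by \eqref{tip1}, and hence inside. Away from the tip, $\nabla P$ and $1/W'$ are bounded. So $u$ is bounded. The density is bounded in $H^3$ and stays at a positive distance from the surface. It is carried by its whole-plane velocity plus a bounded harmonic field. So all its Sobolev norms stay bounded.

Finally, $\p_x^2f(0,t)=w_2/\beta^2\asymp(T-t)^{-2}$. At time $T$ the surface near the tip is
\[
x=-\tfrac16w_3\xi^3+O(\xi^5),\qquad y-f(0,T)=\tfrac12w_2\xi^2+O(\xi^4),
\]
and $w_2>0>w_3$ by \eqref{tip1}. This is the stated cusp.\qed

\appendix

\section{Legendre functions}\label{app:leg}

Let $0<\alpha<1$. We use the following classical facts \cite[Chapter 7]{Le}. The Legendre function $P_\alpha$ is the solution of $((1-s^2)P')'+\alpha(\alpha+1)P=0$ that is regular at $1$, with $P_\alpha(1)=1$. It is holomorphic off $(-\infty,-1]$, has a logarithmic singularity at $-1$, and is positive on $[0,\infty)$. As $s\to\infty$ in the slit plane, $N_\alpha(s)\sim c_\alpha s^\alpha$ with $c_\alpha>0$. For $s>1$,
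\[
P_\alpha(-s+i0)-P_\alpha(-s-i0)=2i\sin(\pi\alpha)P_\alpha(s).
\]

\begin{lemm}\label{lem:leg}
For $X\ge0$ we have $\Re N_\alpha(iX)\ge1$ and $0\le\arg N_\alpha(iX)\le\pi\alpha/2$. If $\frac12<\nu<1$, then $N_\nu'(0)>N_{1-\nu}'(0)>0$, $N_\nu>N_{1-\nu}\ge1$ on $(0,1]$, and
\[
\Re(N_\nu-N_{1-\nu})(iX)\ge cX^2\langle X\rangle^{\nu-2},\qquad\Im(N_\nu-N_{1-\nu})(iX)\ge cX\langle X\rangle^{\nu-1}.
\]
\end{lemm}

\begin{proof}
On $[0,1)$ the equation gives
\[
(1-s^2)N_\alpha'=\alpha(\alpha+1)\int_s^1N_\alpha,\qquad
(1-s^2)(N_\nu'N_{1-\nu}-N_\nu N_{1-\nu}')=(4\nu-2)\int_s^1N_\nu N_{1-\nu}.
\]
Both right sides are positive. This proves the statements on the real axis.

The real and imaginary parts of $N_\alpha(iX)$ solve $((1+X^2)y')'=\alpha(\alpha+1)y$, with Cauchy data $(1,0)$ and $(0,N_\alpha'(0))$. Iterating the integral form of this equation shows that they increase with $X$, and that for $X>0$ they are strictly larger for $\alpha=\nu$ than for $\alpha=1-\nu$. The two lower bounds follow from this, the Taylor expansion at $0$, and the behavior at infinity. The Wronskian of the two parts is $N_\alpha'(0)/(1+X^2)>0$. So the argument increases, from $0$ to $\pi\alpha/2$.
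\end{proof}

\section{Density of the moments}

\begin{lemm}\label{lem:dense}
The space $\mathcal V$ is dense in $C^1[0,1]$.
\end{lemm}

\begin{proof}
In the plane, $u=\mathbb P(Ge_1)$, where $\mathbb P$ is the Leray projection and $e_1$ is the direction of gravity. Smooth compactly supported data have local smooth solutions \cite{CGO}, and
\[
\dot{\mathcal E}=\int Gu_1=\|u\|_{L^2}^2 .
\]
We claim that for each $n\ge0$ some symmetric datum of mean zero has $\mathcal E^{(n)}(0)\ne0$. If this failed for some $n$, then $\mathcal E^{(n)}$ would vanish along all such solutions, and so would all higher derivatives. So it suffices to treat odd $n$.

Let $\phi\in C_c^\infty$ be symmetric, nonzero and of mean zero, and let $u_\phi=\mathbb P(\phi e_1)$. This field is not zero. Its first component is not zero either, since $\int\phi\,u_{\phi,1}=\|u_\phi\|_{L^2}^2$. The integral of $u_{\phi,1}^2$ in $\Im z$ is thus a nonzero integrable function of $\Re z$, so it is not affine. Hence there is $B\in C_c^\infty(\R)$ with $\int B''(\Re z)u_{\phi,1}^2\ne0$. Consider the datum
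\[
G_R=\chi_0(\Im z/R)\,B'(\Re z)+R^{-1/4}\phi .
\]
The first term times $e_1$ differs from a gradient by $O(R^{-1/2})$ in every $H^k$. So $R^{1/4}u(0)\to u_\phi$ in every $H^k$ as $R\to\infty$. Also $\nabla G_R$ is bounded in every $C^k$ and converges locally to $B''e_1$. Differentiating the equation in time gives, by induction,
\[
R^{1/4}\p_t^ju(0)\to\mathcal L^ju_\phi,\qquad\mathcal Lu=-\mathbb P(B''u_1e_1).
\]
The operator $\mathcal L$ is bounded and self-adjoint on divergence free fields, and $\mathcal Lu_\phi\ne0$. Therefore
\[
R^{1/2}\mathcal E^{(2j+1)}(0)\to4^j\|\mathcal L^ju_\phi\|_{L^2}^2\ne0,
\]
which proves the claim.

For small real $a$, the solution $aG(\cdot,at)$ exists on $[0,1]$, so $a\mathcal E(at)\in\mathcal V$. Suppose that a continuous functional on $C^1[0,1]$ annihilates $\mathcal V$. Differentiating $n+1$ times in $a$ at $a=0$ shows that it annihilates $t^n$. This holds for all $n$, so the functional is zero.
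\end{proof}

\begin{thebibliography}{99}\small
\bibitem{AMZ} Ar.~Abanov, M.~Mineev-Weinstein, A.~Zabrodin, Self-similarity in Laplacian growth, \emph{Physica D} 235 (2007).
\bibitem{AK} T.~Alazard, H.~Koch, The Hele-Shaw semi-flow, preprint, 2023.
\bibitem{AMS} T.~Alazard, N.~Meunier, D.~Smets, Lyapunov functions, identities and the Cauchy problem for the Hele-Shaw equation, \emph{Comm. Math. Phys.} 377 (2020).
\bibitem{ABC} L.~Alp\"oge, T.~Buckmaster, M.~P.~Coiculescu, Extending the C\'ordoba--Mart\'inez-Zoroa IPM blow-up to uniformly space-time smooth forcing, arXiv:2609.16470.
\bibitem{CCFG13} \'A.~Castro, D.~C\'ordoba, C.~Fefferman, F.~Gancedo, Breakdown of smoothness for the Muskat problem, \emph{Arch. Ration. Mech. Anal.} 208 (2013).
\bibitem{CCFG} \'A.~Castro, D.~C\'ordoba, C.~Fefferman, F.~Gancedo, Splash singularities for the one-phase Muskat problem in stable regimes, \emph{Arch. Ration. Mech. Anal.} 222 (2016).
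\bibitem{CCFGL} \'A.~Castro, D.~C\'ordoba, C.~Fefferman, F.~Gancedo, M.~L\'opez-Fern\'andez, Rayleigh--Taylor breakdown for the Muskat problem with applications to water waves, \emph{Ann. of Math.} 175 (2012).
\bibitem{CV} P.~Constantin, V.~Vicol, Nonlinear maximum principles for dissipative linear nonlocal operators and applications, \emph{Geom. Funct. Anal.} 22 (2012).
\bibitem{CC} A.~C\'ordoba, D.~C\'ordoba, A maximum principle applied to quasi-geostrophic equations, \emph{Comm. Math. Phys.} 249 (2004).
\bibitem{CGO} D.~C\'ordoba, F.~Gancedo, R.~Orive, Analytical behavior of two-dimensional incompressible flow in porous media, \emph{J. Math. Phys.} 48 (2007).
\bibitem{CMZ} D.~C\'ordoba, L.~Mart\'inez-Zoroa, Finite time singularities of smooth solutions for the 2D incompressible porous media (IPM) equation with a smooth source, arXiv:2410.22920.
\bibitem{Dai} M.~Dai, Finite-time blowup for 2D unforced IPM, arXiv:2610.06712.
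\bibitem{DGN} H.~Dong, F.~Gancedo, H.~Q.~Nguyen, Global well-posedness for the one-phase Muskat problem, \emph{Comm. Pure Appl. Math.} 76 (2023).
\bibitem{EJ} C.~M.~Elliott, V.~Janovsk\'y, A variational inequality approach to Hele-Shaw flow with a moving boundary, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 88 (1981).
\bibitem{EEK} V.~M.~Entov, P.~I.~Etingof, D.~Ya.~Kleinbock, Hele-Shaw flows with a free boundary produced by multipoles, \emph{European J. Appl. Math.} 4 (1993).
\bibitem{Ho} S.~D.~Howison, Cusp development in Hele-Shaw flow with a free surface, \emph{SIAM J. Appl. Math.} 46 (1986).
\bibitem{KLV} J.~R.~King, A.~A.~Lacey, J.~L.~V\'azquez, Persistence of corners in free boundaries in Hele-Shaw flow, \emph{European J. Appl. Math.} 6 (1995).
\bibitem{LN} M.~Latocca, H.~Q.~Nguyen, Well-posedness of the free boundary incompressible porous media equation, arXiv:2503.19409.
\bibitem{Le} N.~N.~Lebedev, \emph{Special Functions and Their Applications}, Dover, 1972.
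\bibitem{Ri} S.~Richardson, Hele Shaw flows with a free boundary produced by the injection of fluid into a narrow channel, \emph{J. Fluid Mech.} 56 (1972).
\bibitem{Sa} M.~Sakai, Regularity of free boundaries in two dimensions, \emph{Ann. Scuola Norm. Sup. Pisa} 20 (1993).
\bibitem{Tu} Y.~Tu, Saffman--Taylor problem in sector geometry: solution and selection, \emph{Phys. Rev. A} 44 (1991).
\bibitem{WY} L.~Wan, J.~Yang, On the free-boundary incompressible porous media equations with surface tension, arXiv:2611.11818.
\bibitem{Zheng} F.~Zheng, Finite-time blowup of the IPM equation from smooth initial data without forcing, arXiv:2610.06544.
\bibitem{Zl} A.~Zlato\v s, The 2D Muskat problem II: stable regime small data singularity on the half-plane, preprint, 2024.
\end{thebibliography}

\end{document}
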